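\documentclass{amsproc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{conjecture}[subsection]{Conjecture}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\bfT}{\mathbf{T}}
\newcommand{\bfZ}{\mathbf{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\vol}{vol}
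\DeclareMathOperator{\mult}{mult}

\title[Multiplicities at the bottom of the length spectrum]{Multiplicities at the Bottom of the Length Spectrum of Arithmetic Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a form of Margulis' uniform discreteness conjecture in which closed geodesics are counted with multiplicity. For a neat element of a cocompact congruence lattice in a rank one group, length times multiplicity is bounded below by a fixed power of the discriminant of the trace field. We obtain the corresponding result for flats in every semisimple group. Finally, we construct arithmetic Fuchsian groups with trace field of degree $d$ and $r$ rationally independent lengths of size $d^{1-1/r}$. This is optimal up to logarithms, and shows that the exponent in a theorem of Fr\k{a}czyk and Pham is sharp. Margulis' conjecture itself remains open.
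\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $G$ be a semisimple Lie group without compact factors, acting on its symmetric space $X$. This paper is about the short closed geodesics of $\Gamma\backslash X$, as $\Gamma$ runs through the cocompact arithmetic lattices of $G$. Write $\ell(\gamma)$ for the translation length of $\gamma\in\Gamma$. The central problem goes back to Margulis \cite[Chapter IX, \S4.21]{Margulis}:

\begin{conjecture}[Margulis]
\label{conj:Margulis}
There is $\varepsilon>0$, depending only on $G$, such that $\ell(\gamma)\geq\varepsilon$ for every element $\gamma$ of infinite order in an irreducible cocompact arithmetic lattice of $G$.
\end{conjecture}

The difficulty lies entirely with lattices whose trace field $k$ has large degree $d$. For $G=\SL_2(\R)$, the conjecture is equivalent to the following special case of Lehmer's problem \cite{NeumannReid,Sury}.

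\begin{conjecture}[Salem conjecture]
\label{conj:Salem}
Salem numbers do not accumulate at $1$.
\end{conjecture}

Pham and Thilmany \cite{PhamThilmany} and Fr\k{a}czyk and Pham \cite{FP} related Conjecture \ref{conj:Margulis} for other groups to cases of Lehmer's problem. The best unconditional estimate is $\ell(\gamma)\gg(\log\log d/\log d)^3$, which comes from Dobrowolski's theorem \cite{Dobrowolski}.

We do not prove these conjectures, and we do not improve Dobrowolski's bound for a single geodesic. What we show is that the conjectured lower bound holds, with an exponential margin, once geodesics are counted with multiplicity.

By a \emph{congruence lattice} we mean a congruence subgroup of $\bfG(k)$, where $\bfG$ is simply connected and absolutely almost simple (see \S\ref{ss:lattices}). Call $\gamma\in\Gamma$ \emph{neat} if the eigenvalues of $\Ad\gamma$ generate a nontrivial torsion-free group. In a cocompact lattice, every element of infinite order has a neat power, and in $\SL_2(\R)$ or $\SL_2(\C)$ it is itself neat. The \emph{multiplicity} $\mult(\gamma)$ is the number of conjugacy classes of $\Gamma$ that are conjugate to $\gamma$ in $\bfG(k)$. All of them give closed geodesics of length $\ell(\gamma)$. Let $\Delta_k$ be the absolute value of the discriminant of $k$.

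\begin{theoremA}
\label{thm:A}
Let $G$ have real rank one. There is $c>0$, depending only on $G$, such that for every cocompact congruence lattice $\Gamma\subset G$ with trace field $k$, and every neat $\gamma\in\Gamma$,
\[
\mult(\gamma)\cdot\ell(\gamma)\geq c\,\Delta_k^{1/25}.
\]
In particular, $\mult(\gamma)\cdot\ell(\gamma)\gg_G 1.17^{\,d}$.
\end{theoremA}

Thus a short geodesic never comes alone. It is one of exponentially many geodesics of the same length, and the shorter it is, the more of them there must be.

In higher rank, geodesics sweep out flats. The points of $X$ that $\gamma$ moves by the least distance form a symmetric subspace. The centralizer of $\gamma$ in $\Gamma$ acts on the Euclidean factor of this subspace through a lattice of translations, and we let $v(\gamma)$ be the covolume of that lattice. In rank one, $v(\gamma)\leq \ell(\gamma)$. Theorem \ref{thm:A} is therefore a special case of

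\begin{theoremA}
\label{thm:B}
Let $G$ be semisimple and let $\eta>0$. There are constants $c=c(G)>0$ and $C=C(G,\eta)$ such that for every cocompact congruence lattice $\Gamma\subset G$ with trace field $k$ of degree $d$, and every neat $\gamma\in\Gamma$,
\[
\mult(\gamma)\cdot v(\gamma)\geq \max\big\{c\,\Delta_k^{1/25},\ C^{-d}\Delta_k^{1/2-\eta}\big\}.
\]
\end{theoremA}

The link between multiplicities and class numbers is classical. It has been used to estimate the volumes of packets of torus orbits in a fixed arithmetic quotient \cite{ELMV}, and class numbers of $\Q$-tori of fixed dimension are estimated in \cite{Tsimerman,UllmoYafaev}. Mean multiplicities of long geodesics on a fixed orbifold are studied in \cite{BLMT,Grebennikov,CMRT}. The point of Theorems \ref{thm:A} and \ref{thm:B} is their uniformity in the trace field. In this respect the closest work is that of Stark \cite{Stark} and Odlyzko \cite{Odlyzko} on class numbers of CM fields of growing degree, and we follow their analytic strategy.

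That strategy requires control of a possible real zero of a Dedekind zeta function $\zeta_F$. Stark's unconditional bound loses a factor $[F:\Q]!$, whereas our margin is only exponential in the degree. We use the following instead.

\begin{theoremA}
\label{thm:C}
There is an absolute constant $c>0$ such that, for every number field $F$ of degree $n$, the function $\zeta_F$ has no zero in the interval $\big[1-c/\log(3n^n\Delta_F),\,1\big)$.
\end{theoremA}

For quadratic fields, this is the recent theorem of OpenAI \cite{OpenAI}, and our proof is built on the method introduced there. Banks \cite{Banks} has applied that method to quadratic extensions of a fixed base field. Zero-free half-planes for Hecke $L$-functions have also been announced (see \cite{Liu} and the references in \cite{Banks}). A half-plane independent of $F$ is stronger than Theorem \ref{thm:C}, so we claim no priority for the statement. We include a short proof, which makes Theorems \ref{thm:A} and \ref{thm:B} independent of those works.

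Our last result concerns the lengths themselves. Fr\k{a}czyk and Pham \cite[\S5]{FP} proved that two lengths whose squares are independent over $\Q$ cannot both be much smaller than $d^{1/2}(\log d)^{-C}$. On the other hand, the arithmetic Margulis lemma of Fr\k{a}czyk, Hurtado and Raimbault \cite{FHR} controls the loops at a given point up to length $\varepsilon d$. One may wonder which of these scales governs the length spectrum. We determine the scale at which $r$ independent lengths can first appear, for every $r$.

\begin{theoremA}
\label{thm:D}
Fix $r\geq2$.
\begin{enumerate}
\item Let $G$ have real rank one, and let $\Gamma\subset G$ be a cocompact congruence lattice with trace field of degree $d$. If the lengths of $\gamma_1,\dots,\gamma_r\in\Gamma$ are linearly independent over $\Q$, then
\[
\ell(\gamma_1)\cdots\ell(\gamma_r)\gg_{G,r} d^{\,r-1}(\log 3d)^{-C(r)}.
\]
\item Let $a_1,\dots,a_r>\max\{r,3\}$ be distinct primes whose product is sufficiently large in terms of $r$. There is a cocompact congruence lattice $\Gamma\subset\SL_2(\R)$, with trace field of degree $d\asymp_r a_1\cdots a_r$, containing elements $\gamma_1,\dots,\gamma_r$ whose lengths are linearly independent over $\Q$ and satisfy
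\[
\ell(\gamma_i)\asymp_r d/a_i .
\]
In particular, $\ell(\gamma_1)\cdots\ell(\gamma_r)\asymp_r d^{\,r-1}$.
\end{enumerate}
\end{theoremA}

The first part follows from the argument of \cite{FP}. The new content is the second. Primes of comparable size give $r$ independent lengths of size $d^{1-1/r}$. By the Gelfond--Schneider theorem, the ratio of two of these lengths is transcendental, so their squares are independent too. Hence the exponent $1/2$ of Fr\k{a}czyk and Pham cannot be improved, even for surfaces.

\subsection{Ideas of the proofs}

Strong approximation bounds $\mult(\gamma)$ from below by the class number of a torus $\bfT$, the abelianization of the centralizer of $\gamma$. The regulator of $\bfT$ is $O(v(\gamma))$. In the class number formula, each dimension of $\bfT$ gains a factor $\Delta_k^{1/2}$ and loses a factor $(2\pi)^d$, together with some factors at small primes. Since $k$ is almost totally real, its root discriminant is asymptotically larger than $60>(2\pi)^2$, and the explicit formula shows that small primes raise the discriminant by more than they cost. It remains to compare an Artin $L$-function at $1$ and at $1+\varepsilon$, which is where Theorem \ref{thm:C} enters.

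To prove Theorem \ref{thm:C}, we evaluate monomials in all conjugates but one on a box of integers in a quadratic extension of $F$. If $F$ had few primes of degree one, Frobenius congruences would make the resulting determinant too divisible. A pigeonhole argument on the weights of the variables keeps the losses small in large degree.

For Theorem \ref{thm:D}, we use a curve defined by Chebyshev polynomials and a function on it that has exactly one zero outside the cube $[-2,2]^r$. The coordinates of that zero are the required traces.

\subsection{Notation}
The trace field is $k$, and $d=[k:\Q]$. We write $\A$ and $\A_f$ for its rings of adeles and finite adeles, and $q_v$ for the size of the residue field at a finite place $v$. For a $k$-group $\mathbf H$ we put $H_\infty=\mathbf H(k\otimes\R)$. Subscripts on $\ll$, $\gg$ and $\asymp$ indicate the parameters on which the implied constants may depend.

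\section{Algebraic and analytic preliminaries}

This section collects what we need about centralizers, tori and zeta functions. The space $X$ carries the metric given by the Killing form.

\subsection{Congruence lattices}
\label{ss:lattices}
Let $\bfG$ be a simply connected, absolutely almost simple, anisotropic $k$-group such that $G_\infty$ is the product of $G$ and a compact group. For a compact open subgroup $\cK\subset\bfG(\A_f)$, the group $\Gamma=\bfG(k)\cap\cK$ is a cocompact lattice in $G$. These are our cocompact congruence lattices. If $G$ has $s$ simple factors, then $\bfG(k_v)$ is compact at all but $s$ archimedean places. In particular, $k$ has at least $d-2s$ real places. Strong approximation \cite[Theorem 7.12]{PR} gives
\begin{equation}
\label{eq:SA}
\bfG(\A_f)=\bfG(k)\,\cK .
\end{equation}

\begin{lemma}
\label{lem:centralizer}
Let $\gamma\in\Gamma$ be neat. Its centralizer $\bfZ$ in $\bfG$ is connected and reductive, and $\bfT=\bfZ/\bfZ^{\mathrm{der}}$ is an anisotropic torus of positive dimension. The quotient map $\pi\colon\bfZ(\A_f)\to\bfT(\A_f)$ is surjective.
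\end{lemma}

\begin{proof}
As $\bfG$ is anisotropic, $\gamma$ is semisimple. By neatness, the Zariski closure of $\langle\Ad\gamma\rangle$ is a nontrivial torus. Let $\mathbf S\subset\bfG$ be the identity component of its preimage. The centralizer $\mathbf M$ of $\mathbf S$ is connected and reductive, and it contains $\bfZ$. The map $z\mapsto[z,\gamma]$ sends $\mathbf M$ to the finite center of $\bfG$, so it is trivial. Thus $\bfZ=\mathbf M$.

The torus $\bfT$ is isogenous to the connected center of $\bfZ$, which contains $\mathbf S$ and is anisotropic. Over $\bar k$, the group $\bfZ$ is a Levi subgroup of $\bfG$, so $\bfZ^{\mathrm{der}}$ is simply connected. By Kneser's theorem, $H^1(k_v,\bfZ^{\mathrm{der}})$ is trivial at every finite place, so $\pi$ is surjective on $k_v$-points. By Lang's theorem and Hensel's lemma, it is surjective on integral points at almost all places. (See \cite[Chapter 6]{PR} for both theorems.)
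\end{proof}

\subsection{Class numbers of tori}
\label{ss:tori}
Let $\bfT$ be an anisotropic $k$-torus of dimension $n$, with splitting field $E$. The group $\Gal(E/k)$ acts faithfully on the character lattice. There are only finitely many possibilities for this action when $n$ is given. Let $\chi$ be its character, let $L(s,\chi)=\prod_{v\nmid\infty}L_v(s)$ be the Artin $L$-function, and let $\mathfrak f=\prod_v q_v^{a_v}$ be the norm of the Artin conductor. If $n_v$ is the rank of the invariants of the inertia group $I_v$, then $a_v\geq n-n_v$.

For a basis $\xi_1,\dots,\xi_n$ of the character lattice, put $\omega=\bigwedge_i d\xi_i/\xi_i$. This form is Galois invariant up to sign, so it defines a Haar measure $|\omega|_v$ on each $\bfT(k_v)$. If $v$ is real and $\bfT(k_v)$ is compact, its volume is $(2\pi)^n$. Let $U=\prod U_v$ be the maximal compact subgroup of $\bfT(\A_f)$, and let $\Lambda=\bfT(k)\cap U$. Define
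\[
h(\bfT)=\big|\bfT(k)\backslash\bfT(\A_f)/U\big|,\qquad R(\bfT)=(2\pi)^{-nd}\vol(\Lambda\backslash T_\infty).
\]

We use the following facts. Let $\cT_v$ be the identity component of the N\'eron model of $\bfT$ at a finite place $v$, and put $\varphi_v=[U_v:\cT_v(\cO_v)]$.
\begin{enumerate}
\item (Ono \cite{Ono}.) The volume $\tau(\bfT)$ of $\bfT(k)\backslash\bfT(\A)$ for the measure
\[
\Delta_k^{-n/2}L(1,\chi)^{-1}\prod_{v\mid\infty}|\omega|_v\prod_{v\nmid\infty}L_v(1)|\omega|_v
\]
is the order of $H^1(E/k,X^*(\bfT))$ divided by the order of a subgroup of $H^2(E/k,X^*(\bfT))$. Hence $\tau(\bfT)\gg_n1$. The product formula allows us to use $\omega$ here in place of a $k$-rational form.
\item (Chai, Yu and de Shalit \cite{ChaiYu}.) The base change conductor of $\bfT$ at $v$ is $a_v/2$. That is, $|\omega|_v=q_v^{-a_v/2}|\omega_v|_v$, where $\omega_v$ generates the invariant top forms on $\cT_v$.
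\item (See \cite[Chapter 11 and Appendix B]{KP}.) The special fiber of $\cT_v$ has $q_v^n/L_v(1)$ rational points. The group $U_v/\cT_v(\cO_v)$ embeds in the torsion subgroup of the coinvariants $X_*(\bfT)_{I_v}$.
\end{enumerate}
By (2) and (3), we have $L_v(1)\vol(U_v)=\varphi_vq_v^{-a_v/2}$. Then (1) gives the class number formula
\begin{equation}
\label{eq:CNF}
h(\bfT)R(\bfT)=\tau(\bfT)\left(\frac{\Delta_k^{1/2}}{(2\pi)^d}\right)^{n}L(1,\chi)\prod_{v\nmid\infty}\frac{q_v^{a_v/2}}{\varphi_v}.
\end{equation}

We need a sharp bound for $\varphi_v$. The argument below is the one used by Perelman to count extremal points of Alexandrov spaces (see \cite{Lebedeva}).

\begin{lemma}
\label{lem:components}
We have $\varphi_v\leq 2^{\,n-n_v}$.
\end{lemma}

\begin{proof}
Write $I=I_v$. Let $Y\subset X_*(\bfT)$ be the kernel of $\sum_{g\in I}g$. It has rank $n-n_v$, and the torsion subgroup of $X_*(\bfT)_I$ is a quotient of the finite group $Y_I$. Let $Y^*$ be the dual lattice. Then $Y_I$ is dual to $Y'/Y^*$, where
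\[
Y'=\{x\in Y^*\otimes\R: x-gx\in Y^*\text{ for all }g\in I\}.
\]
Choose an $I$-invariant inner product, and let $y$ lie in the Voronoi cell of $Y^*$ around $0$. For $x\in Y'$ and $g\in I$,
\[
\langle y,x-gx\rangle\leq\tfrac12|x-gx|^2=|x|^2-\langle x,gx\rangle .
\]
Since $\sum_g gx=0$, averaging over $g$ gives $\langle y,x\rangle\leq|x|^2$. So $y/2$ lies in the Voronoi cell of $Y'$. Comparing volumes, $[Y':Y^*]\leq2^{\,n-n_v}$.
\end{proof}

\subsection{Dedekind zeta functions}
Let $F$ be a number field. By Minkowski's bound, $[F:\Q]\ll\log3\Delta_F$. Put
\[
S_F(\sigma)=\sum_\rho\operatorname{Re}\frac1{\sigma-\rho},
\]
where $\rho$ runs over the nontrivial zeros of $\zeta_F$. All terms are positive for $\sigma>1$. The Hadamard factorization gives, for $1<\sigma\leq2$,
\begin{equation}
\label{eq:Hadamard}
0<-\frac{\zeta_F'}{\zeta_F}(\sigma)=\frac1{\sigma-1}-S_F(\sigma)+O(\log3\Delta_F).
\end{equation}
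For $F\neq\Q$, every zero with $|1-\rho|\leq1/(4\log\Delta_F)$ is real \cite[Lemma 3]{Stark}.

We also use the discriminant bound derived from Weil's explicit formula \cite{Poitou}. We take the test function $f(x)=e^{-\varepsilon|x|}$, which is positive and has positive Fourier transform. If $k$ has $r_1$ real places and $\gamma_0$ is Euler's constant, the bound reads
\begin{align*}
\log\Delta_k\geq{}& r_1+d(\gamma_0+\log4\pi)-d\int_0^\infty\frac{1-f(x)}{\sinh x}\,dx-r_1\int_0^\infty\frac{1-f(x)}{2\cosh^2(x/2)}\,dx\\
&-4\int_0^\infty f(x)\,dx+4\sum_{v\nmid\infty}\sum_{j\geq1}\frac{\log q_v}{1+q_v^{\,j}}\,f(j\log q_v).
\end{align*}
The first two integrals are at most $\varepsilon\pi^2/4$ and $2\varepsilon\log2$, and $1+\gamma_0+\log4\pi>4.1$. So for $0<\varepsilon\leq1/100$ and $r_1\geq d-2s$,
\begin{equation}
\label{eq:Odlyzko}
\log\Delta_k\geq4.06\,d+4\sum_{v\nmid\infty}\frac{q_v^{-\varepsilon}\log q_v}{1+q_v}-\frac4\varepsilon-2s .
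\end{equation}

\section{Real zeros of Dedekind zeta functions}

In this section we prove Theorem \ref{thm:C}. We may assume that $n=[F:\Q]\geq2$. Put
\[
\cL=\log(3n^n\Delta_F),\qquad \lambda=\cL/n .
\]
All implied constants in this section are absolute. Let $\nu(p)$ be the number of primes of $F$ of norm $p$. The main step is a lower bound of Mertens type.

\begin{proposition}
\label{prop:Mertens}
There is an absolute constant $C_0$ such that, for every integer $N$ with $\log N\geq C_0\cL$,
\[
\sum_{p\leq N^3}\nu(p)\frac{\log p}p\geq\frac38\log N-C_0\cL .
\]
\end{proposition}

We begin with two lemmas. The first uses an idea from \cite{BSTTTZ}.

\begin{lemma}
\label{lem:basis}
A number field $E$ of degree $m$ has a $\Q$-basis consisting of algebraic integers all of whose conjugates have modulus at most $\Delta_E^{2/m}$.
\end{lemma}

\begin{proof}
Let $1\leq\mu_1\leq\dots\leq\mu_m$ be the successive minima of $\cO_E$ for the norm $\max_\sigma|\sigma(x)|$. By Minkowski's second theorem, $\prod\mu_i\leq\Delta_E^{1/2}$. Hence $\mu_j\leq\Delta_E^{1/m}$ for $j=\lfloor m/2\rfloor+1$. Let $W$ be the span of $j$ independent integers of norm at most $\mu_j$. Their pairwise products span $E$. Otherwise there would be $z\neq0$ with $zW$ orthogonal to $W$ for the trace form, which is impossible because $2j>m$.
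\end{proof}

The second is the interpolation lemma of \cite{OpenAI}, which is stated there for $m=4$. The same proof works for all $m$, and we recall it.

\begin{lemma}
\label{lem:interpolation}
Let $m\geq 2$, and let $A\colon\C^m\to\C^{m-1}$ be a surjective linear map whose kernel is spanned by a vector with $\Q$-linearly independent coordinates. Let $b_1,\dots,b_{m-1}\geq0$ be integers with $\prod(b_j+1)>(mN)^m$. Then every function on $\{0,\dots,N-1\}^m$ has the form $Q\circ A$, for a polynomial $Q$ with $\deg_{z_j}Q\leq b_j+mN$ for all $j$.
\end{lemma}

\begin{proof}
If not, there is a nonempty subset $\Sigma$ of the box and there are nonzero coefficients $c_w$ such that $\sum_{w\in\Sigma}c_wQ(Aw)=0$ for all such $Q$. Let $P$ be the convex hull of $\Sigma$. The dilate $mP$ contains at most $(mN)^m$ integer points. So there is a polynomial $R\neq0$, with $\deg_{z_j}R\leq b_j$, such that $R\circ A$ vanishes at all of them.

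Among the points $x\in\Z^m$ with $R(Ax)\neq0$, choose one closest to $mP$. Let $y$ be the point of $mP$ nearest to $x$, and put $h=x-y\neq0$. Let $\Phi$ be the face of $P$ on which $\langle h,\cdot\rangle$ is maximal. Then $y/m\in\Phi$ and $\dim\Phi\leq m-1$. By Carath\'eodory's theorem, $y/m$ is a convex combination of at most $m$ points of $\Sigma\cap\Phi$. One of them, say $u$, has coefficient at least $1/m$. Hence $y-u\in(m-1)P$.

Let $w\in\Sigma\setminus\Phi$. The point $y-u+w$ lies in $mP$, and it differs from $x-u+w$ by $h$. Since $\langle h,u-w\rangle>0$, moving it slightly towards $y$ brings it closer to $x-u+w$. So $x-u+w$ is closer to $mP$ than $x$ is, and therefore $R(A(x-u+w))=0$.

The set $\Sigma\cap\Phi$ lies in a rational affine hyperplane. By the hypothesis on the kernel, $A$ maps this hyperplane bijectively onto $\C^{m-1}$. On it, each coordinate of $w$ is thus an affine function of $Aw$. Lagrange interpolation in each coordinate gives a polynomial $R_1$ of degree at most $mN$ with $R_1(Au)=1$ and $R_1(Aw)=0$ for all other $w\in\Sigma\cap\Phi$.

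Taking $Q(z)=R_1(z)R(z+A(x-u))$, we obtain $c_uR(Ax)=0$. This is a contradiction.
\end{proof}

\subsection{The determinant}
By Chebyshev's estimate, there is a prime $q\nmid\Delta_F$ with $q\ll\log3\Delta_F$. The field $E=F(\sqrt q)$ has degree $m=2n$, and $\Delta_E\leq\Delta_F^2(4q)^n$. Thus
\begin{equation}
\label{eq:lambda}
\log m\ll\lambda,\qquad \frac{\log\Delta_E}m\ll\lambda .
\end{equation}
Number the embeddings $\sigma_0,\dots,\sigma_{m-1}$ of $E$ into $\C$ so that $\sigma_0$ and $\sigma_1$ agree on $F$. Let $\theta_1,\dots,\theta_m$ be the basis from Lemma \ref{lem:basis}, and put
\[
B=\Big\{\sum w_i\theta_i: w_i\in\Z,\ 0\leq w_i<N\Big\},\qquad M=|B|=N^m .
\]
To each $a\in\Z_{\geq0}^{m-1}$ we attach the row vector
\[
\big(\sigma_1(\theta)^{a_1}\cdots\sigma_{m-1}(\theta)^{a_{m-1}}\big)_{\theta\in B}\in\C^B .
\]
Note that $\sigma_0$ is omitted. The kernel of $A=(\sigma_1,\dots,\sigma_{m-1})$ on $E\otimes\C$ is spanned by the vector with coordinates $\sigma_0(\theta_i^*)$, where $(\theta_i^*)$ is the dual basis for the trace form. These coordinates are independent over $\Q$, so Lemma \ref{lem:interpolation} applies.

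For $1\leq H\leq N$, give $a$ the weight $a_1+H(a_2+\dots+a_{m-1})$. Choose a set $\mathcal A_H$ of $M$ exponents whose rows form a basis of $\C^B$, and whose total weight is minimal. By the exchange property,
\begin{equation}
\label{eq:greedy}
\text{every row is a combination of rows from $\mathcal A_H$ of no greater weight.}
\end{equation}
Let $\alpha_H$ and $\beta_H$ be the averages over $\mathcal A_H$ of $a_1$ and of $a_2+\dots+a_{m-1}$. Put
\[
f(H)=\alpha_H+H\beta_H,\qquad V_H=(N^m/H)^{1/(m-1)}\geq N .
\]

\begin{lemma}
\label{lem:weights}
If $\log N\geq C_0\cL$ with $C_0$ large enough, then there is $H$ with $8m^2\leq H\leq N$ such that $a_1\leq N^3$ for all $a\in\mathcal A_H$, and
\[
\beta_H\leq\frac{\alpha_H}{4m},\qquad \alpha_H\geq\frac{mN}2,\qquad \log\frac{\alpha_H}H\geq\frac m{m-1}\log N-O(\log m).
\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:interpolation} with $b_1=\lfloor m^2HV_H\rfloor$ and $b_j=\lfloor m^2V_H\rfloor$ for $j\geq2$. It shows that the rows of weight at most $m^3HV_H$ span $\C^B$. By \eqref{eq:greedy}, every element of $\mathcal A_H$ has weight at most $m^3HV_H\leq N^3$. On the other hand, the number of exponents of weight at most $HV_H/4$ is at most $H(V_H/2)^{m-1}\leq M/2$. Hence
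\begin{equation}
\label{eq:fH}
V_H/8\leq f(H)/H\leq m^3V_H .
\end{equation}

Let $H_j=2^{j+2}m^2$ for $0\leq j\leq J=\lceil6m\log(8m^3)\rceil$. We have $H_J\leq N$ when $C_0$ is large. Using the set $\mathcal A_H$ with the parameter $H/2$ shows that $f(H/2)\leq(f(H)+\alpha_H)/2$. Suppose that $\alpha_H<f(H)/2m$ for each of $H=H_1,\dots,H_J$. Then
\[
\frac{f(H_0)}{H_0}\leq e^{J/2m}\,\frac{f(H_J)}{H_J}.
\]
By \eqref{eq:fH}, this gives $2^{J/(m-1)}\leq8m^3e^{J/2m}$, which contradicts the choice of $J$.

So for some $H=H_j$ with $j\geq1$, we have $\alpha_H\geq f(H)/2m\geq HV_H/16m$. As $H\geq8m^2$, it follows that $\beta_H\leq f(H)/H\leq\alpha_H/4m$ and $\alpha_H\geq mN/2$. The last claim holds because $\log H\ll m\log m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:Mertens}]
Take $H$ as in Lemma \ref{lem:weights}, and write $\alpha=\alpha_H$. Let $D\neq0$ be the determinant of the rows indexed by $\mathcal A_H$. It is an algebraic integer in the Galois closure $\tilde E$ of $E$. We estimate
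\[
\Xi=\frac{\log|N_{\tilde E/\Q}(D)|}{M\alpha\,[\tilde E:\Q]}
\]
in two ways.

All conjugates of elements of $B$ have modulus at most $mN\Delta_E^{2/m}$. Also $\frac12\log M\leq mN/2\leq\alpha$. So Hadamard's inequality, \eqref{eq:lambda} and Lemma \ref{lem:weights} give
\begin{equation}
\label{eq:upper}
\Xi\leq\Big(1+\frac1{4m}\Big)\log N+O(\lambda).
\end{equation}

Now let $p>H$ be a prime not dividing $\Delta_E$, and let $\mathfrak P$ be a prime of $\tilde E$ above $p$. The Frobenius element at $\mathfrak P$ sends $\sigma_1$ to some $\sigma_j$, and then
\[
\sigma_1(\theta)^p\equiv\sigma_j(\theta)\pmod{\mathfrak P}\qquad(\theta\in B).
\]
Suppose that $j\neq0$. In the row indexed by $a$, replace the factor $\sigma_1(\theta)^{a_1}$ by
\[
\sigma_1(\theta)^{a_1-pt}\big(\sigma_1(\theta)^p-\sigma_j(\theta)\big)^t,\qquad t=\lfloor a_1/p\rfloor .
\]
Since $p>H$, this adds a combination of rows of strictly smaller weight. By \eqref{eq:greedy}, making this replacement in every row is a unipotent transformation, so it does not change $D$. Hence
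\[
\operatorname{ord}_{\mathfrak P}D\geq\sum_{a\in\mathcal A_H}\lfloor a_1/p\rfloor .
\]
Suppose instead that $j=0$. Then Frobenius fixes $\sigma_1(F)$ pointwise, so $\mathfrak P$ lies over a prime of $\sigma_1(F)$ of norm $p$. This happens for a proportion at most $\nu(p)/n$ of the primes $\mathfrak P$ above $p$. Summing over $p$, we get
\[
\Xi\geq\frac1{M\alpha}\sum_{a\in\mathcal A_H}\sum_{p>H}\Big\lfloor\frac{a_1}p\Big\rfloor\log p\;-\;\frac1n\sum_{p\leq N^3}\nu(p)\frac{\log p}p\;-\sum_{p\mid\Delta_E,\ p>H}\frac{\log p}p .
\]
The last sum is at most $(\log\Delta_E)/H\ll\lambda$. The estimates of Mertens and Chebyshev give $\sum_{p>H}\lfloor x/p\rfloor\log p\geq x\log(x/H)-O(x)$ for all $x\geq0$. By the convexity of $x\log x$, the first term is at least $\log(\alpha/H)-O(1)$. Lemma \ref{lem:weights} now yields
\begin{equation}
\label{eq:lower}
\Xi\geq\frac m{m-1}\log N-\frac1n\sum_{p\leq N^3}\nu(p)\frac{\log p}p-O(\lambda).
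\end{equation}
Compare \eqref{eq:upper} with \eqref{eq:lower}, and multiply by $n=m/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $\beta\in(0,1)$ be a zero of $\zeta_F$, and put $\sigma=1+1/\log N^3$. By \eqref{eq:Hadamard},
\[
e^{-1}\sum_{p\leq N^3}\nu(p)\frac{\log p}p\leq\frac1{\sigma-1}-\frac1{\sigma-\beta}+O(\cL)\leq9(1-\beta)(\log N)^2+O(\cL).
\]
Take $N=\lceil e^{C\cL}\rceil$, where $C$ is a large absolute constant. Proposition \ref{prop:Mertens} then gives $(1-\beta)\log N\gg1$.
\end{proof}

\section{Counting geodesics of a given length}

We now prove Theorems \ref{thm:A} and \ref{thm:B}. They follow from a lower bound for class numbers of tori that is uniform in the base field. We keep the notation of \S\ref{ss:tori}.

\begin{proposition}
\label{prop:tori}
Let $k$ have at most $s$ complex places, let $\bfT$ be an anisotropic $k$-torus of dimension $n\geq1$, and let $\eta>0$. Then
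\[
h(\bfT)R(\bfT)\gg_{n,s}\Delta_k^{1/25}\,\mathfrak f^{1/100}
\qquad\text{and}\qquad
h(\bfT)R(\bfT)\geq C(n,\eta)^{-d}\,\Delta_k^{n/2-\eta}.
\]
\end{proposition}

We first move from $1$ into the region where the Euler product converges.

\begin{lemma}
\label{lem:shift}
There is a constant $C_1=C_1(n)$ such that, for $0<\varepsilon\leq1$,
\[
L(1,\chi)\gg_{n,\varepsilon}(\Delta_k\mathfrak f)^{-C_1\varepsilon}\,L(1+\varepsilon,\chi).
\]
\end{lemma}

\begin{proof}
Let $F$ be a number field of degree $m$. Put $\cL=\log(3m^m\Delta_F)$ and $g_F(\sigma)=(\sigma-1)\zeta_F(\sigma)$. By \eqref{eq:Hadamard}, for $1<\sigma\leq2$,
\[
\frac{g_F'}{g_F}(\sigma)=S_F(\sigma)+O(\log3\Delta_F),\qquad 0\leq S_F(\sigma)\leq\frac1{\sigma-1}+O(\log3\Delta_F).
\]
By Theorem \ref{thm:C} and the fact recalled after \eqref{eq:Hadamard}, every zero satisfies $|1-\rho|\gg1/\cL$. Let $1<\sigma\leq\sigma_1=1+1/\cL$. Then $|\sigma_1-\rho|\ll|\sigma-\rho|$ for every zero, and so $S_F(\sigma)\ll S_F(\sigma_1)\ll\cL$. We integrate separately below and above $\sigma_1$. Since $\cL\ll(\log3\Delta_F)^2$, this gives
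\begin{equation}
\label{eq:g}
\left|\log\frac{g_F(1+\varepsilon)}{g_F(1)}\right|\leq\log\cL+O(1+\varepsilon\log3\Delta_F)\leq O(\varepsilon\log\Delta_F)+O_\varepsilon(1).
\end{equation}

The character $\chi$ is rational-valued. By Artin's induction theorem, $\chi=\sum_Hc_H\operatorname{Ind}_H1$, where $H$ runs over the subgroups of $\Gal(E/k)$ and the $c_H$ are rational numbers bounded in terms of $n$. As $\bfT$ is anisotropic, $\sum c_H=\langle\chi,1\rangle=0$. Therefore
\[
\log L(\sigma,\chi)=\sum_Hc_H\log g_{E^H}(\sigma)\qquad(\sigma\geq1).
\]
Because the representation is faithful, each nontrivial ramification group contributes to $a_v$. The conductor-discriminant formula then gives $\Delta_{E^H}\leq\Delta_E\leq(\Delta_k\mathfrak f)^{[E:k]}$. The lemma follows by applying \eqref{eq:g} to each $E^H$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tori}]
Let $0<\varepsilon\leq1/100$ and $\sigma=1+\varepsilon$. We claim that at every finite place,
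\begin{equation}
\label{eq:local}
\frac{q_v^{a_v/2}}{\varphi_v}\,L_v(\sigma)\geq q_v^{a_v/50}\,(1+q_v^{-\sigma})^{-n}.
\end{equation}
Indeed, $L_v(\sigma)\geq(1+q_v^{-\sigma})^{-n_v}$. By Lemma \ref{lem:components} and $a_v\geq n-n_v$, we have $q_v^{0.48a_v}/\varphi_v\geq(q_v^{0.48}/2)^{n-n_v}$. So it suffices to see that $q^{0.48}(1+q^{-1.01})\geq2$ for all integers $q\geq2$. For $q=2,3,4$, the left side exceeds $2.08$, $2.25$ and $2.42$ respectively. For $q\geq5$, we already have $q^{0.48}>2$.

Put
\[
\Omega=d\log2\pi+\sum_{v\nmid\infty}\log(1+q_v^{-\sigma}).
\]
Combining \eqref{eq:CNF}, Lemma \ref{lem:shift} and \eqref{eq:local}, we obtain
\begin{equation}
\label{eq:key}
h(\bfT)R(\bfT)\gg_{n,\varepsilon}\mathfrak f^{1/50}\,(\Delta_k\mathfrak f)^{-C_1\varepsilon}\,\big(\Delta_k^{1/2}e^{-\Omega}\big)^n .
\end{equation}
We have $e^\Omega\leq(2\pi\zeta(\sigma))^d$. Choosing $\varepsilon$ with $C_1\varepsilon\leq\min\{\eta,1/50\}$ proves the second estimate.

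For the first estimate, we compare $\Omega$ with \eqref{eq:Odlyzko} term by term. We have $4.06>2.2\log2\pi$. Moreover, for every integer $q\geq2$,
\[
\frac{4q^{-\varepsilon}\log q}{1+q}\geq2.2\log(1+q^{-\sigma}).
\]
For $q=2$, the left side exceeds $0.91$ and the right side is below $0.90$. For $q\geq3$, the left side exceeds $3q^{-\sigma}$. Hence $\log\Delta_k\geq2.2\,\Omega-4/\varepsilon-2s$, and so
\[
\Delta_k^{1/2}e^{-\Omega}\gg_{s,\varepsilon}\Delta_k^{1/2-5/11}=\Delta_k^{1/22}.
\]
Insert this in \eqref{eq:key}, and fix $\varepsilon$ with $C_1\varepsilon\leq1/200$. Since $\frac1{22}-\frac1{200}>\frac1{25}$, the first estimate follows.
\end{proof}

It remains to interpret $h(\bfT)$ and $R(\bfT)$ geometrically. Let $\gamma\in\Gamma$ be neat, and let $\bfZ$, $\bfT$ and $\pi$ be as in Lemma \ref{lem:centralizer}.

\begin{lemma}
\label{lem:mult}
We have $\mult(\gamma)\geq h(\bfT)$.
\end{lemma}

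\begin{proof}
By \eqref{eq:SA}, each $x\in\bfZ(\A_f)$ can be written as $x=g_x^{-1}u_x$, with $g_x\in\bfG(k)$ and $u_x\in\cK$. Since $x$ commutes with $\gamma$,
\[
\gamma_x:=g_x\gamma g_x^{-1}=u_x\gamma u_x^{-1}\in\bfG(k)\cap\cK=\Gamma .
\]
Suppose that $\delta\gamma_x\delta^{-1}=\gamma_y$ for some $\delta\in\Gamma$. Then $z=g_y^{-1}\delta g_x$ lies in $\bfZ(k)$, and
\[
y^{-1}zx=u_y^{-1}\delta u_x\in\cK\cap\bfZ(\A_f).
\]
This last group is compact, so $\pi$ maps it into $U$. Thus $\pi(x)$ and $\pi(y)$ have the same class in $\bfT(k)\backslash\bfT(\A_f)/U$. As $\pi$ is surjective, the elements $\gamma_x$ represent at least $h(\bfT)$ conjugacy classes of $\Gamma$.
\end{proof}

\begin{lemma}
\label{lem:regulator}
We have $R(\bfT)\ll_G v(\gamma)$.
\end{lemma}

\begin{proof}
The set of points of minimal displacement of $\gamma$ is the symmetric space of $Z_\infty$. The map $\pi$ identifies its Euclidean factor with the quotient $\mathfrak a$ of $T_\infty$ by its maximal compact subgroup, and $Z_\infty$ acts on $\mathfrak a$ by translations through $\pi$. Let $\mu$ be the push-forward to $\mathfrak a$ of $\prod_{v\mid\infty}|\omega|_v$. We have $\pi(\Gamma\cap\bfZ(k))\subset\Lambda$. So $\vol(\Lambda\backslash T_\infty)$ is at most the $\mu$-covolume of the image of $\Gamma\cap\bfZ(k)$ in $\mathfrak a$.

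The measure $\mu$ is a multiple of the Riemannian measure, and the multiple is a product over the archimedean places. A place where $\bfG(k_v)$ is compact contributes $(2\pi)^n$. At each of the other $s$ places, the contribution depends only on the conjugacy class of $\bfZ$ under $\bfG(k_v)$. There are finitely many such classes, since $\bfZ$ is determined by a maximal torus and a set of roots. So the multiple is $O_G((2\pi)^{nd})$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
The dimension of $\bfT$ and the number of complex places of $k$ are bounded in terms of $G$. By Lemmas \ref{lem:mult} and \ref{lem:regulator},
\[
\mult(\gamma)\,v(\gamma)\gg_Gh(\bfT)R(\bfT).
\]
Proposition \ref{prop:tori} now gives Theorem \ref{thm:B}. In rank one, $\mathfrak a$ is the axis of $\gamma$, and $\gamma$ translates it by $\ell(\gamma)$. So $v(\gamma)\leq\ell(\gamma)$, which gives the main inequality of Theorem \ref{thm:A}. The last assertion of that theorem follows from \eqref{eq:Odlyzko}, as $e^{4.06/25}>1.17$.
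\end{proof}

\section{Constructing independent short geodesics}

In this last section we prove Theorem \ref{thm:D}. As in \cite{FP}, the lower bound comes from the following theorem, in which $\underline h$ is the absolute logarithmic Weil height.

\begin{theorem}[Amoroso--David {\cite[Theorem 1.6]{AD}}]
\label{thm:AD}
If $\lambda_1,\dots,\lambda_r$ are multiplicatively independent elements of a number field of degree $D$, then $\prod\underline h(\lambda_i)\gg_rD^{-1}(\log3D)^{-C(r)}$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:D} (1)]
Let $\lambda_i$ be an eigenvalue of $\Ad\gamma_i$ of largest modulus at the noncompact place. Since $G$ has rank one, $\log|\lambda_i|$ is a fixed multiple of $\ell(\gamma_i)$. So the $\lambda_i$ are multiplicatively independent. They are algebraic integers of bounded degree over $k$, and they have modulus $1$ above every compact place. Hence $\underline h(\lambda_i)\ll_G\ell(\gamma_i)/d$. Now apply Theorem \ref{thm:AD} with $D\ll_{G,r}d$.
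\end{proof}

\subsection{A system of Chebyshev equations}
We turn to the construction. From now on, implied constants depend only on $r$. Let $P_a\in\Z[x]$ be the monic polynomial with $P_a(z+z^{-1})=z^a+z^{-a}$.

Put $A=a_1\cdots a_r$. Choose $1\leq b_i<a_i$ with $b_i\cdot iA/a_i\equiv1\pmod{a_i}$. Then $\sum_i ib_i/a_i\in\Z+1/A$. Choose $t\in\{2,3\}$ so that
\begin{equation}
\label{eq:n}
t+\sum_{i=1}^r\frac{ib_i}{a_i}=n+\frac1A\qquad\text{with $n$ even.}
\end{equation}
Note that $2\leq n\leq r^2+3$. Let $Q\in\Z[w]$ be the polynomial with $Q(\cos\theta)=\cos n\theta$, and let $M=3\cdot2^{r+2}$. Put
\[
f=w^t\prod_{i=1}^rP_{b_i}(x_i),\qquad g=f+w-MQ(w).
\]
We consider the following system in the unknowns $w,x_1,\dots,x_r$:
\begin{equation}
\label{eq:system}
P_{a_i}(x_i)=w^i\quad(1\leq i\leq r),\qquad g=0 .
\end{equation}

\begin{proposition}
\label{prop:system}
The system \eqref{eq:system} has exactly $nA+1$ complex solutions. Their coordinates are algebraic integers, and they form a single Galois orbit. All but one lie in $(-1,1)\times(-2,2)^r$. The remaining one is real and satisfies
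\[
A\log4\leq\log w\ll A,\qquad x_i=2\cosh(y_i/a_i),\quad\text{where } y_i>0 \text{ and } 2\cosh y_i=w^i .
\]
\end{proposition}

\begin{proof}
The first $r$ equations define a ring $\mathcal R$ which is free of rank $A$ over $\Z[w]$. Let $\mathcal N\in\Z[w]$ be the determinant of multiplication by $g$ on $\mathcal R$. Its value at $w$ is the product of the values of $g$ at the $A$ points above $w$. As $|w|\to\infty$, we have $|x_i|\sim|w|^{i/a_i}$ at each of these points, so $|g|\sim|w|^{n+1/A}$ by \eqref{eq:n}. Therefore $\mathcal N$ has degree $nA+1$ and leading coefficient $\pm1$. It follows that all solutions are integral. Their number is at most $\dim_\Q(\mathcal R/g\mathcal R)\otimes\Q=\deg\mathcal N=nA+1$.

For $w\in[-1,1]$, the equation $P_{a_i}(x_i)=w^i$ has $a_i$ distinct roots in $(-2,2)$, which depend continuously on $w$. This gives $A$ disjoint arcs above $[-1,1]$. On each of them, $|f+w|\leq2^r+1<M$. Since $Q$ takes the values $1$ and $-1$ alternately at $n+1$ points of $[-1,1]$, the function $g$ has at least $n$ zeros in the interior of each arc. We have found $nA$ solutions.

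For $w\geq2$, define $y_i\geq0$ by $2\cosh y_i=w^i$, and put $x_i=2\cosh(y_i/a_i)$. The first $r$ equations hold, and $w^i/2\leq e^{y_i}\leq w^i$. By \eqref{eq:n},
\[
2^{-r}w^{n+1/A}\leq f+w\leq2^{r+1}w^{n+1/A},\qquad w^n\leq Q(w)\leq(2w)^n .
\]
So $g<0$ at $w=4^A$, and $g>0$ at $w=(2^{r+n+1}M)^A$. This gives one more solution, and there can be no others.

Finally, suppose that some Galois orbit of solutions omits this last one. On that orbit, $w$ is an algebraic integer with all its conjugates in $(-1,1)$, so $w=0$. But then $g=-MQ(0)\neq0$, because $n$ is even. Hence there is only one orbit.
\end{proof}

\subsection{Salem numbers with a common trace field}
Let $(w,x_1,\dots,x_r)$ now denote the large solution, and let $k\subset\R$ be the field it generates. By Proposition \ref{prop:system}, $k$ is totally real of degree $d=nA+1\asymp A$. Put
\[
\alpha_i=e^{y_i/a_i},\qquad K_i=k(\alpha_i)=k\big(\sqrt{w^{2i}-4}\big).
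\]
Then $\alpha_i+\alpha_i^{-1}=x_i>2$, while every other embedding of $k$ sends $x_i$ into $(-2,2)$. So $\alpha_i$ is a Salem number, and $K_i$ is a quadratic extension of $k$ which is complex above all the other real places. Moreover,
\begin{equation}
\label{eq:size}
\log\alpha_i=y_i/a_i\asymp d/a_i .
\end{equation}

\begin{lemma}
\label{lem:independent}
If $A$ is large enough, then $\alpha_1,\dots,\alpha_r$ are multiplicatively independent.
\end{lemma}

\begin{proof}
Suppose that $K_i=K_j$ for some $i<j$. By Dirichlet's unit theorem, the positive units of this field with relative norm $1$ form an infinite cyclic group. Its generator $\alpha>1$ is a Salem number of degree at most $2d$, so $\log\alpha\gg1/d$ by Dobrowolski's theorem \cite{Dobrowolski}. Both $y_i$ and $y_j$ are integer multiples of $\log\alpha$.

Write $y_i=i\log w-\delta_i$, where
\[
\delta_i=-\log\frac{1+\sqrt{1-4w^{-2i}}}2 .
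\]
Then $0<\delta_j<\delta_i\ll w^{-2}\leq16^{-A}$. So $iy_j-jy_i=j\delta_i-i\delta_j$ is a nonzero multiple of $\log\alpha$ of size $O(16^{-A})$. This is impossible for large $A$.

The fields $K_i$ are therefore distinct. So the classes of the $\alpha_i$ in $\bar k^\times\otimes\Q$ are nonzero eigenvectors of $\Gal(\bar k/k)$ for distinct quadratic characters. Such vectors are linearly independent.
\end{proof}

\begin{lemma}
\label{lem:inert}
Infinitely many primes of $k$ are inert in all of $K_1,\dots,K_r$.
\end{lemma}

\begin{proof}
Since each $a_i$ is odd and $3\mid M$, the origin solves \eqref{eq:system} modulo $3$. At the origin, $P_{a_i}'(0)=\pm a_i$ is a unit modulo $3$. The differential of $g$ there is $dw$ modulo $3$, because $w^2$ divides $f$. So the Jacobian is invertible, and Hensel's lemma gives a solution over $\Z_3$ with $w\equiv0\pmod3$.

This solution defines an embedding $k\to\Q_3$, under which each $w^{2i}-4$ is a unit and not a square. The corresponding prime is inert in every $K_i$. By Chebotarev's theorem, infinitely many primes have the same Frobenius element in the compositum of the $K_i$.
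\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D} (2)]
The number $d-1=nA$ is even. So there is a quaternion algebra $\mathcal B$ over $k$ that ramifies exactly at the $d-1$ real places other than the given one, and at two of the primes from Lemma \ref{lem:inert}. None of these places splits in $K_i$, so each $K_i$ embeds in $\mathcal B$.

We use the following case of a theorem of Chinburg and Friedman \cite[Theorem 3.3]{CF}. If a quaternion algebra splits at some archimedean place and ramifies at some finite place, then every quadratic $\cO_k$-order that embeds in the algebra embeds in each of its maximal orders.

Fix a maximal order of $\mathcal B$, and let $\Gamma$ be its group of elements of reduced norm $1$. This is a cocompact congruence lattice in $\SL_2(\R)$ with trace field $k$. By the theorem just quoted, applied to $\cO_k[\alpha_i]$, it contains an element $\gamma_i$ with eigenvalues $\alpha_i^{\pm1}$ for each $i$. The length $\ell(\gamma_i)$ is a fixed multiple of $\log\alpha_i$. The result now follows from \eqref{eq:size} and Lemma \ref{lem:independent}.
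\end{proof}

\end{document}
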